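\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\s}{{\mathbf S}^2}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\p}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\CL}{\mathcal L}
\newcommand{\CF}{\mathcal F}
\newcommand{\CE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\title{Liouville quantum gravity and random hyperbolic spheres:\\ the spectrum converges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Budd and Curien showed that a Weil--Petersson random hyperbolic sphere with many cusps converges, as a metric measure space, to the Brownian map (TBM). Miller and Sheffield showed that TBM determines a conformal structure, and hence a Laplacian, through its equivalence with $\sqrt{8/3}$-Liouville quantum gravity (LQG). We prove that the hyperbolic Laplacian converges to this operator. The eigenvalues, multiplied by the area, converge jointly in law to the eigenvalues of TBM, and hyperbolic Brownian motion converges to Liouville Brownian motion. No unknown constant appears in either limit.

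In particular, the spectral gap of a typical hyperbolic sphere with $n$ cusps is of order exactly $1/n$, which matches Zograf's deterministic upper bound.
\end{abstract}

\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Overview}

The Brownian map (TBM) is a random metric measure space homeomorphic to the sphere $\s^2$. Miller and Sheffield \cite{MS1,MS2,MS3} identified it with the $\sqrt{8/3}$-Liouville quantum gravity (LQG) sphere and proved that it determines its own conformal structure. It therefore has a Brownian motion \cite{GRV,Be} and a spectrum \cite{BW}. One motivation given in \cite{MS3} is that one can then ask whether diffusions on the surfaces which approximate TBM converge to the diffusion on TBM.

We answer this question for hyperbolic surfaces. Let $X_n$ be a hyperbolic sphere with $n+1$ cusps, sampled from the normalized Weil--Petersson measure on $\mathcal M_{0,n+1}$. Its area is $|X_n|=2\pi(n-1)$ and the essential spectrum of its Laplacian is $[1/4,\infty)$. We write $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for the min--max values of the Laplacian. Those below $1/4$ are its eigenvalues.

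Zograf \cite{Z1} proved that $\lambda_1\le 8\pi/|X|$ for every hyperbolic sphere $X$ with sufficiently many cusps, and Hide and Thomas \cite{HT1,HT2} proved that there are many small eigenvalues. As far as we know, no matching lower bound for $\lambda_1(X_n)$ was available. Convergence to TBM as a metric measure space gives no lower bound. It does not control the conformal structure, and it does not see a small region attached by a long thin neck, which produces a small eigenvalue.

The closest earlier results concern planar maps. Convergence to LQG under a discrete conformal embedding was proved for mated-CRT maps and for the Poisson--Voronoi tessellation of the Brownian disk \cite{GMS1,GMS2}, for uniform triangulations under the Cardy embedding \cite{HS}, for tree-weighted maps \cite{Ho,HY}, and for FK maps \cite{OA1}. The preprints \cite{OA2,OA3} establish convergence of the spectrum for FK--Ising maps and convergence to Liouville Brownian motion for FK--Ising and tree-weighted maps. Each of these models either is built from LQG or carries a statistical mechanics decoration with a mating-of-trees encoding. We use no such structure for $X_n$. Its only link with LQG is through the Brownian snake.

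\subsection{Main results from previous papers}

We identify $\s^2$ with the Riemann sphere. Let $h$ be the field of the unit area $\sqrt{8/3}$-LQG sphere, embedded so that three independent samples from its area measure $\mu_h$ are at $0,1,\infty$. Let $d_h$ be its metric.

\begin{theorem}[\cite{MS1,MS2,MS3}]\label{thm:ms}
The space $(\s^2,d_h,\mu_h)$ has the law of TBM, and $d_h$ is bi-H\"older with respect to the spherical metric. The metric measure space a.s.\ determines its embedding in $\s^2$, up to M\"obius transformations and complex conjugation.
\end{theorem}

The horocycles of length $1$ bound disjoint \emph{cusp neighborhoods}, each of area $1$. The \emph{core} $X^\circ$ of a surface $X$ is their complement. We write $d$ for hyperbolic distance, and measure distances to a cusp from its horocycle of length $1$.

\begin{theorem}[\cite{BC}]\label{thm:bc}
With distances multiplied by $n^{-1/4}$, the core of $X_n$ converges in law to a constant multiple of TBM in the Gromov--Hausdorff sense. The surface $X_n$ with its normalized area converges to the same limit in the Gromov--Prokhorov sense.
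\end{theorem}

We absorb this constant into $d_h$.

\subsection{Main results of current paper}

Write $D(u)=\int|\nabla u|^2$ for the Dirichlet energy, which is conformally invariant. The eigenvalues of TBM are
\[
\Lambda_k=\inf_{\substack{V\subseteq C^\infty(\s^2)\\ \dim V=k+1}}\ \sup_{u\in V\setminus\{0\}}\frac{D(u)}{\int u^2\,d\mu_h}.
\]
By Theorem~\ref{thm:ms}, they are functions of the metric measure space.

\begin{theorem}\label{thm:spectrum}
Jointly with the convergence in Theorem~\ref{thm:bc},
\[
\big(|X_n|\,\lambda_k(X_n)\big)_{k\ge1}\longrightarrow(\Lambda_k)_{k\ge1}\quad\text{in law}.
\]
Almost surely $0<\Lambda_1\le\Lambda_2\le\cdots<\infty$. In particular, $n\lambda_1(X_n)$ converges in law to a strictly positive random variable.
\end{theorem}

Filling in the cusps of $X$ gives a Riemann sphere $\ol X$. Let $\varphi_n\colon\ol X_n\to\s^2$ be the conformal map which takes three uniformly chosen cusps to $0,1,\infty$. Let $\mu_n$ be the image under $\varphi_n$ of the normalized hyperbolic area.

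\begin{theorem}\label{thm:bm}
The surfaces $X_n$ can be coupled with $h$ so that the following hold in probability.
\begin{enumerate}
\item[(i)] $n^{-1/4}d(x,y)-d_h(\varphi_n(x),\varphi_n(y))\to0$ uniformly in $x,y\in X_n^\circ$.
\item[(ii)] $\int u^2d\mu_n\to\int u^2d\mu_h$ uniformly over smooth $u$ in the unit ball of $H^1(\s^2)$.
\item[(iii)] Let $W$ be stationary Brownian motion on $X_n$. The conditional law of $t\mapsto\varphi_n(W_{|X_n|t})$ given $X_n$ converges, for the locally uniform topology, to the conditional law given $h$ of stationary Liouville Brownian motion with speed measure $\mu_h$.
\end{enumerate}
\end{theorem}

Both Brownian motions in (iii) have Dirichlet form $D/2$. We do not obtain a rate of convergence, and we treat only genus zero.

\subsection{Proof strategy}

We first let $n$ be random and of order $N$, and return to fixed $n$ at the end. There are four steps.

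\emph{Step 1.} Let $\beta(R)$ be a high quantile of the capacity of a metric annulus of size $R$. At this stage we have no useful bound on $\beta$. We show that around \emph{every} point, most of the metric annuli have capacity at most $3\beta(R)$, down to sizes which are a small power of $N$ (Proposition~\ref{prop:good}).

\emph{Step 2.} We divide the Dirichlet energy by the largest relevant value $\beta_N$ of $\beta$ and pass to a limit on the LQG sphere. By Step~1 the limit is $\int\langle a\nabla g,\nabla g\rangle$ for a bounded matrix field $a$. We show that $a(z)$ is a rotation covariant function of the germ of $h$ at $z$, and hence is a scalar (Lemma~\ref{lem:scalar}).

\emph{Step 3.} Planar duality forces this scalar to be $0$ or $\lim1/\beta_N$ (Proposition~\ref{prop:hom}). If $\beta$ were unbounded, the limit would vanish along the scales at which $\beta$ sets a record, contrary to the definition of a quantile. So $\beta$ is bounded and the conformal structures converge. The duality is that of Keller \cite{Ke}, but we must use it with no ellipticity bound. Normalization by a quantile is familiar from first passage percolation \cite{DDDF}.

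\emph{Step 4.} Convergence of the conformal structures still allows traps. The quantitative form of Step~1, together with a bound on bottlenecks, shows that a region carrying a fraction $s$ of the area is at resistance $O(s^{-0.95})$ from the bulk (Proposition~\ref{prop:traps}). Any exponent smaller than $1$ gives convergence of the spectrum.

\subsection{Outline}

Section~\ref{sec:prelim} contains background and volume estimates. Steps 1--3 are in Section~\ref{sec:cap}. Step~4 and the proofs of the main theorems are in Section~\ref{sec:spec}. Appendix~\ref{app} contains two deterministic results.

\section{Preliminaries}\label{sec:prelim}

We write $B(z,r)$ for Euclidean or spherical disks and $B_h(z,r)$ for $d_h$-balls. For $K\subseteq U$ in a Riemann sphere, $\capa(K,U)$ is the infimum of $D(v)$ over continuous $v$ equal to $1$ on $K$ and to $0$ off $U$.

\subsection{Hyperbolic spheres and labeled trees}\label{subsec:trees}

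We recall the encoding of \cite{BC}. Fix a cusp $x_0$ of $X$, the \emph{origin}. The \emph{label} $\ell$ is the signed distance from a horocycle at $x_0$, increasing away from $x_0$. It equals $+\infty$ at the other cusps. A shortest geodesic to $x_0$ is a \emph{ray}. For almost every $X$, the points with more than one ray form a binary plane tree $T$ whose $n$ leaves are the other cusps. Cutting along $T$ gives the region above a periodic chain of circular arcs in the upper half-plane, modulo the period. There $\ell=-\log\operatorname{Im}z$ and the rays are vertical. Two consequences will be used often.
\begin{enumerate}
\item[(R1)] The set $\{\ell>y\}$ retracts along rays onto $T\cap\{\ell>y\}$, so the two sets have the same components.
\item[(R2)] The rays from one side of an edge sweep out area at most $\pi$. If $\ell\ge y$ on the edge, they meet $\{\ell=y-r\}$ in length at most $2e^{-r}$ and $\{\ell\le y-r\}$ in area at most $2e^{-r}$.
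\end{enumerate}
Let $\ell_*=\min_T\ell$. By (R2), the horocycle of length $1$ at $x_0$ has label in $[\ell_*-\log(8n),\ell_*]$.

At an internal vertex, each edge makes the same angle $\alpha$ with the two adjacent rays, and the three angles sum to $\pi$. The angles at the two ends of an edge satisfy $\alpha+\alpha'<\pi$, where the angle at a leaf is $0$. The Weil--Petersson measure corresponds to Lebesgue measure on these angles, with a constant factor for each vertex. (The angles of \cite{BC} are our $\pi-\alpha$.) The volumes satisfy \cite{Z2,MZ}
\begin{equation}\label{eq:vol}
\operatorname{Vol}(\mathcal M_{0,n})\sim c\,n!\,x_c^{-n}n^{-7/2}.
\end{equation}
The \emph{Boltzmann measure} on trees gives each leaf the additional weight $x_c$.

If both angles of an edge are acute, then $\ell$ has a minimum inside the edge, which we call a \emph{cut point}. These are the only interior local minima of $\ell$ along paths in $T$. They divide $T$ into \emph{blobs}. A vertex has at most one obtuse angle, so a blob contains at most one leaf. The number of cut points therefore lies between $n-1$ and $2n$.

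At a cut point the constraint $\alpha+\alpha'<\pi$ is automatic, so the Boltzmann measure factorizes there. Let $\Pi$ be the normalized Boltzmann law of the subtree $\tau$ behind a cut point. The rays from $\tau$ fill a monogon $M(\tau)$, which depends only on $\tau$ and is bounded by the two rays from the cut point. Attaching one leaf at the root of $\tau$ gives a sphere $X(\tau)\supseteq M(\tau)$.

Under $\Pi$, the cut points form a critical Galton--Watson tree, the size of a blob has an exponential tail, and the probability of $n$ leaves is asymptotic to $cn^{-3/2}$ \cite{BC}. The labels of the cut points form a branching random walk. Let $\xi_1,\dots,\xi_k$ be the displacements of the children of the root. They are sums of terms $\pm\log\sin\alpha$, so they have densities, and by H\"older's inequality $k+\max_i|\xi_i|$ has an exponential moment. The weight of a blob does not depend on which of its cut points is the root, so $\E\sum_i\xi_i=0$. The \emph{many-to-one formula} thus expresses expected sums over ancestral lines in terms of the centered random walk with step law $\E\sum_i\delta_{\xi_i}$.

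We use two laws on surfaces. Under $\Q_N$, the tree is rooted at a leaf and has the Boltzmann law conditioned on $N\le n\le2N$. Given $n$, the surface is then $X_n$. Under $\p$, two independent $\Pi$-trees are joined at a cut point $o$ with $\ell(o)=0$. The cusps are exchangeable, so for $f\ge0$,
\begin{equation}\label{eq:reroot}
\Q_N\Big[N^{-2}\sum_x\sum_{o'}f(X,x,o')\Big]\asymp N^{1/2}\,\E\big[f(X,x_0,o);\,N\le n\le2N\big].
\end{equation}
Here $x$ runs over the cusps and $o'$ over the cut points for the origin $x$. A statement involving a cutoff holds \emph{with high probability} (w.h.p.) if its $\Q_N$-probability tends to $1$ when $N\to\infty$ and then the cutoff is sent to its limit.

Outside an event of superpolynomially small probability, for every origin, all blobs have at most $\log^2N$ vertices and all angles at internal vertices exceed $e^{-\log^2N}$. We always discard this event. Internal edges then have length $O(\log^2N)$, and a leaf edge reaches its horocycle within the same distance. Each vertex is within $\log_2n$ edges of a leaf. Each point of the core is within $O(\log n)$ of $T$, because a horizontal segment of length $1$ through it lies over at most $4n$ arcs. Hence the following are all $O(\log^4N)$: the distance from a point of the core to the nearest leaf, and the distances among the cut points and the leaf of one blob. These errors are negligible at the scales of at least $N^{0.005}$ on which we use the tree.

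For a cusp $x$, let $\ell_x$ be the label with origin $x$ which vanishes on the horocycle of length $1$. Let $U(x,r)$ be the component of $\{\ell_x>r\}\subseteq\ol X$ which contains more than half of the cusps, if there is one. By (R1) it contains a fraction at least $1/5$ of the cut points. So in \eqref{eq:reroot} we may require $o\in U(x_0,r)$ at the cost of a constant.

\subsection{The Brownian map and quantum surfaces}\label{subsec:tbm}

Let $\omega=(e,Z)$ be the lifetime and head of a Brownian snake of duration $\sigma$. Let $\Gamma\colon[0,\sigma]\to\s^2$ be the associated space-filling path, embedded by Theorem~\ref{thm:ms} using three uniform times. The field $h$ now has total area $\sigma$. We write $x_*$ for the point where $Z$ is minimal, so that $d_h(x_*,\Gamma(t))=Z_t-\min Z$. Le Gall \cite{LG1,LG2} proved the following.
\begin{itemize}
\item $\Gamma(s)=\Gamma(t)$ exactly when $s,t$ are identified in the tree coded by $e$ or in the tree coded by $Z$.
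\item The skeleton of the first tree is embedded as the \emph{cut locus}, the set of points with several geodesics to $x_*$.
\item The geodesics to $x_*$ are the branches of the second tree. Their interiors avoid the cut locus, and both skeletons have zero area.
\end{itemize}

Theorem~\ref{thm:bc} is proved in \cite{BC}, by the method of \cite{LG3}, in the following joint form. Run the contour of $T$ so that the $i$th leaf is visited at time $i/N$. Then the rescaled height and label functions $\omega_N$ converge to $\omega$, and the rescaled distances between leaves converge uniformly to the distances between the corresponding points of $\Gamma$. Under $\Q_N$, the duration $\sigma$ has a density on $[1,2]$. In a coupling where this convergence is almost sure, Lemma~\ref{lem:homeo} gives homeomorphisms $p_N\colon\ol X\to\s^2$ such that, uniformly,
\begin{equation}\label{eq:p}
N^{-1/4}d(x,y)-d_h(p_Nx,p_Ny)\to0\ \text{ on }X^\circ,\qquad |p_N(i\text{th leaf})-\Gamma(i/N)|\to0,
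\end{equation}
and the images of the cusp neighborhoods shrink to points. The normalized area converges to $\mu_h/\sigma$; note that by Gauss--Bonnet, a monogon $M(\tau)$ with $m$ leaves has area $2\pi m-\pi$.

A \emph{branch} of $\omega$ is an interval $I=[s,t]$ which codes one of the two subtrees above a branch point of the tree of $e$. Its snake is denoted $\omega_I$. Its \emph{slice} $S_I$ is the open set obtained by removing from $\s^2$ the set $\Gamma([0,\sigma]\setminus(s,t))$ and all geodesics from $\Gamma(s)$ to $x_*$.

An \emph{$\epsilon$-branch} of $T$ is the subtree behind a cut point, when both it and the subtree of some sibling have at least $\epsilon N$ leaves. There are at most $C/\epsilon$ of them. Blobs are negligible and the limiting tree is binary, so the $\epsilon$-branches converge to those branches of $\omega$ which, together with their sibling, are longer than $\epsilon$. If $\tau_N$ converges to $I$, then the boundary rays of $M(\tau_N)$ accumulate on geodesics from $\Gamma(s)$. Hence $p_N(M(\tau_N))$ eventually contains each compact subset of $S_I$.

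We use four facts about LQG.
\begin{itemize}
\item On a closed disk avoiding $0,1,\infty$, the law of $h$ is absolutely continuous with respect to that of a Gaussian free field (GFF) \cite{DKRV,AHS}.
\item The metric and the measure are locally determined by $h$, covariantly under rotations. Adding a constant to $h$ multiplies the metric by a constant \cite{GM}.
\item For a GFF and a round annulus, the ratio of the distance around the annulus to the distance across it has all positive moments \cite[Proposition~3.1]{DFGPS}.
\item For fixed $z$, a.s.\ every neighborhood $U$ of $z$ contains a neighborhood $U'$ of $z$ and a point $z_0\notin U'$ such that all geodesics from $U'$ to $U^c$ pass through $z_0$ \cite[Theorem~1.2]{GPS}.
\end{itemize}

The next lemma recovers the snake locally from the field. Reading off time as an enclosed area is an idea of \cite{AJKM}.

\begin{lemma}\label{lem:germ}
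For Lebesgue-a.e.\ $z$, a.s.\ $z$ lies in slices $S_I$ with $|I|$ arbitrarily small. Let $\theta$ be a rotation about $z$, and couple two copies $(h,\omega)$ and $(h',\omega')$ in any way. Almost surely on the event that $h'=h\circ\theta$ near $z$, every sufficiently small such $I$ is matched with a branch $I'$ of $\omega'$ by an isometry $\iota\colon I'\to I$, which carries $\omega'_{I'}$ to $\omega_I$ and satisfies $\theta\circ\Gamma'=\Gamma\circ\iota$.
\end{lemma}
\begin{proof}
By the fourth fact, $z$ is not interior to a geodesic, and any two geodesics from $z$ to $x_*$ meet arbitrarily near $z$ and so coincide. Thus $z$ is a \emph{simple} point, meaning that it has one preimage $t$. The branches containing $t$ shrink to $t$, which proves the first claim.

Choose $U$ so small that $\theta$ is an isometry near $\ol U$, and use $\theta$ to identify the two copies there. In both copies, the distance from a point of $U'$ to the root is its distance to $z_0$ plus a constant. So the two copies have the same label increments, geodesics to the root, cut locus and simple points in $U'$.

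Let $s<s'$ be near $t$, with $\Gamma(s)$ and $\Gamma(s')$ simple. Form a Jordan curve from the arc of the cut locus between these points and their geodesics to $x_*$, stopped where they merge. By Le Gall's description, this curve is the intersection of $\Gamma([s,s'])$ with $\Gamma([0,\sigma]\setminus(s,s'))$. It therefore bounds $\Gamma([s,s'])$, which has area $s'-s$. The same curve arises in the second copy. So the correspondence between times is an isometry on a dense set, and it extends to $\iota$. Finally, distances in the tree of $e$ are the quadratic variations of the labels along arcs of the cut locus.
\end{proof}

\begin{lemma}\label{lem:round}
There is a constant $M$ such that the following holds a.s. For every $z\in\s^2$, there is a set of integers $j$ of lower density at least $1/2$ such that, with $\rho=9^{-j}$ and some $r>0$, the ball $B_h(z,\rho/4)$ contains a loop surrounding $B(z,3r)$ and $B_h(z,8\rho)\subseteq B(z,Mr)$.
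\end{lemma}
\begin{proof}
By absolute continuity, and by changing the three marked points, it suffices to treat a whole-plane GFF on a bounded set. Let $e^{Y_k(w)}$ be the ratio of the distances around and across $B(w,2^{-k})\setminus B(w,2^{-k-1})$. In logarithmic coordinates about $w$, the radial part of the field has independent increments, and its lateral part is an Ornstein--Uhlenbeck process with a spectral gap. H\"older's inequality and hypercontractivity \cite{Ne} give a fixed $p$ such that $\E\prod_kf(Y_k)\le\prod_k\|f(Y_k)\|_p$ for $f\ge0$, when $k$ runs over integers of one parity. So for each $\epsilon>0$ there is $A$ such that
\[
\sum_{k\le K}(Y_k(w)-A)_+\le\epsilon K
\]
except with probability $8^{-K}$. Almost surely this holds for all large $K$ and all $w$ in a grid of mesh $2^{-K-10}$.

Let $r_+(\rho)$ be the Euclidean outradius of $B_h(z,\rho)$. By Theorem~\ref{thm:ms}, $r_+(\rho)\ge\rho^C$ for small $\rho$. Put $A_1=8e^{A+2}$. For $j\le J$, let $k$ be least with $2^{1-k}\le r_+(\rho/A_1)$. Then $k\le K:=C'J$ for large $J$, with $C'$ independent of $A$. Take the grid point $w$ nearest to $z$, and put $a_k=d_h(z,\partial B(z,2^{1-k}))\le\rho/A_1$. The ball $B_h(z,(1+e^{Y_k})a_k)$ contains a loop surrounding $B(z,2^{-k-2})$. So the first requirement holds with $3r=2^{-k-2}$, unless $A_1\le\rho/a_k<4(1+e^{Y_k})$. For each $k$ this excludes at most $(Y_k-A)_+$ values of $j$. For small $\epsilon$, at most $J/4$ values are excluded in all.

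The sum over $j\le J$ of $\log(r_+(8\rho)/r_+(\rho/A_1))$ telescopes to $O(J)$. So for large $M$ the second requirement also fails at most $J/4$ times.
\end{proof}

\subsection{Volume and bottleneck estimates}

Put $\Sigma^2=\E\sum_i\xi_i^2$, $\varsigma^2=\E[k(k-1)]$ and $u(r)=\Pi[\ell_*\le-r]$, where the root has label $0$. Part (i) below is a variant of a theorem of Lalley and Shao \cite{LS}. The exponents in (ii) are those of the conditioned snake \cite{LGW}.

\begin{lemma}\label{lem:brw}
\begin{enumerate}
\item[(i)] We have $u(r)\sim c_*r^{-2}$ with $c_*=6\Sigma^2/\varsigma^2$. The same holds for the tail of the largest label of a cut point.
\item[(ii)] Fix $2<p<4$ and $1<q<3$. Let $\mathcal H_w$ be the set of cut points whose ancestral line contains a label at most $\ell_*+w$. For large $w$ and $R\ge4w$,
\[
\E\Big[\sum_{v\in\mathcal H_w}(w+\ell(v)-\ell_*)^{p-2};\ \ell_*\le-R\Big]\le Cw^p(w/R)^{q-1}.
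\]
\item[(iii)] Let $y\le0$, let $r$ be large, and let $\delta\ge1/r$ be small. The $\p$-probability that $\ell_*\le y-2r$, and that fewer than $\delta r^4$ leaves lie in blobs rooted at labels at most $y+2r$, is at most $Cr^{-2}\exp(-c\delta^{-1/4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\mathcal Tv(r)=1-\E\prod_i(1-v(r+\xi_i))$, so that $u=\mathcal Tu$ on $(0,\infty)$. Suppose that $v\ge\mathcal Tv$ on $(r_0,\infty)$ and $v\ge u$ elsewhere. The tree is finite, so iteration gives $v\ge u$. The same holds with all inequalities reversed. If $v=c/x^2$ near a large $x$, Taylor's formula gives
\[
\mathcal Tv-v=\big(3\Sigma^2c-\varsigma^2c^2/2+o(1)\big)x^{-4}.
\]
For $c>c_*$, take $v=c/(r-r_0+A)^2$ above $r_0-A/2$ and $v=1$ below, with $A$ large and then $r_0$ large. For $c<c_*$, take $r_0=0$, with $v=c/(r+A)^2$ above $-A/2$ and $v=0$ below. The same proof applies to $-\ell$.

(ii) Choose $b\in w\Z$ with $\ell_*-b\in[w,2w)$ and measure heights from $b$. Along an ancestral line, the requirement that the side trees stay above $b$ gives the kernel
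\[
\mathcal Kf(x)=\E\sum_if(x+\xi_i)\one_{\{x+\xi_i\ge w\}}\prod_{j\ne i}(1-u(x+\xi_j)).
\]
By (i), $\mathcal Kx^a\le x^a+\frac12\Sigma^2(a(a-1)-12+o(1))x^{a-2}$. The coefficient is negative for $-3<a<4$. Taking $a=-q$, the lines from height $x$ to their first visit to $[w,3w]$ have total weight at most $(3w/x)^q$. Taking $a=p$ gives $\sum_m\mathcal K^mx^{p-2}\le Cw^p$ on $[w,3w]$. Now sum over the starting heights $x=-b\ge R$.

(iii) Follow a line to its first label at most $y-r$. Except for an event of weight $Ce^{-cr}$, it overshoots both $y$ and $y-r$ by at most $r/2$. Its chance of continuing to $y-2r$ is then at most $u(r/2)$.

Consider the $\delta^{1/4}r^2$ steps after the line first passes $y$. By Bernstein's inequality it stays in $(y-r,y+r)$ during these steps, except with probability $C\exp(-c\delta^{-1/4})$. By (i), each step independently has probability at least $c(\delta r^4)^{-1/2}-Cr^{-2}$ of producing a side tree with at least $\delta r^4$ leaves whose cut points rise by less than $r$. The probability that no step does so is at most $\exp(-c\delta^{-1/4})$. The many-to-one formula completes the proof.
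\end{proof}

Let $V(x,r)$ be $N^{-1}$ times the number of cusps within distance $rN^{1/4}$ of $x$.

\begin{proposition}\label{prop:volume}
W.h.p.\ the following hold for every cusp $x$.
\begin{enumerate}
\item[(i)] $V(x,r)\ge r^{4.01}$ for $N^{-0.24}\le r\le r_0$.
\item[(ii)] For $N^{-0.21}\le s\le s_0$, the set $U(x,s^{1.05}N^{1/4})$ exists and its complement has area less than $s|X|$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) We claim that for a uniform cusp $x$, every $A$, and $r\ge N^{-0.244}$,
\begin{equation}\label{eq:V}
\Q_N[V(x,r)\le r^{4.005}]\le C_Ar^A.
\end{equation}
Put $r'=rN^{1/4}/10$. On this event, a positive fraction of the cut points lie more than $3r'$ above $\ell_*$. We use one of them as the root in \eqref{eq:reroot}. Apply Lemma~\ref{lem:brw}(iii) at scale $r'$, with $\delta$ of order $r^{0.005}$, to each $y\in r'\Z\cap[-r^{-A}N^{1/4},0]$. Lemma~\ref{lem:brw}(i) handles the event that $\ell_*$ is lower still. This proves \eqref{eq:V}.

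A union bound gives $V(\cdot,r)\ge r^{4.008}$ at one dyadic scale just below $N^{-0.24}$. Suppose that this bound holds at $r/2$ and fails at $r$. Then at least $(r/2)^{4.008}N$ cusps $x'$ have $V(x',r/3)\le(r/3)^{4.005}$. By \eqref{eq:V} and Markov's inequality, this has probability at most $Cr$. Sum over dyadic $r\le r_0$.

(ii) By \eqref{eq:p}, w.h.p.\ as $\delta\to0$, $U(x,\delta N^{1/4})$ exists for all $x$. We work on this event and on that of (i). Lemma~\ref{lem:brw}(ii) with $p=3.995$ and $q=2.995$, together with \eqref{eq:reroot}, gives
\begin{equation}\label{eq:hull}
\Q_N\Big[N^{-2}\sum_x\sum_{x'\notin U(x,wN^{1/4})}\big(w+N^{-1/4}d(x,x')\big)^{1.995}\Big]\le C_\delta w^{5.99}.
\end{equation}
Fix a small $c>0$ and put $r=s^{0.51}$. If $V(x,r)\ge cs$ for some $x$, then $(csN)^2$ pairs of cusps are within $3rN^{1/4}$ of each other. By \eqref{eq:hull} at scale $4r$, this has probability at most $Cr^{3.995}s^{-2}\le Cs^{0.03}$.

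Suppose that this does not happen, and put $w=s^{1.05}$. Suppose that $2csN$ cusps lie outside $U(x,2wN^{1/4})$. There are at least $w^{4.01}N$ cusps $x''$ within $wN^{1/4}$ of $x$. For each of them, at least $csN$ cusps lie outside $U(x'',4wN^{1/4})$ and at distance more than $rN^{1/4}$ from $x''$. By \eqref{eq:hull}, this has probability at most $Cw^{1.98}r^{-1.995}s^{-1}\le Cs^{0.06}$. Both bounds are summable over dyadic $s$.

It remains to pass from cusps to area. Cut $T$ at the first cut points below level $2wN^{1/4}$. The subtrees removed have at most twice as many edges as leaves. By (R2), their rays cover area at most $CcsN$. Again by (R2), the other rays contribute at most $1$ to the area outside $U(x,wN^{1/4})$.
\end{proof}

\section{Capacities are of order one}\label{sec:cap}

\subsection{A single annulus}

We work under $\p$. For $y<0$, let $\CL_y$ be the set of cut points which are the first on their ancestral line to have label at most $y$. The \emph{overshoot} of $v\in\CL_y$ is $y-\ell(v)$. Let $\CF_y$ be generated by the tree cut at $\CL_y$. Given $\CF_y$, the subtrees behind $\CL_y$ are independent with law $\Pi$. Let $H_y$ be the component of $\{\ell>y\}$ containing $o$, and put
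\[
C_X(a,b)=\capa(H_a,H_b),\qquad b<a<0.
\]
By (R1) this is $\CF_b$-measurable.

Fix a large $R$. A subtree is \emph{deep} if its labels descend at least $R$ below that of its root. The \emph{list} of $(X,y)$ consists of the deep subtrees behind $\CL_y$, with their overshoots, in contour order. We call $(X,y)$ \emph{tame} if $n\le e^{\sqrt R}$ and all overshoots in $\CL_y$ are at most $R/2$. The list essentially determines the capacity.

\begin{lemma}\label{lem:compare}
Fix $J$ and let $R$ be large. If $(X,y)$ and $(X',y')$ are tame and have the same list, of length $j\le J$, then
\[
C_X(y-2R,y-7R)\le2C_{X'}(y'-4R,y'-5R)+1.
\]
\end{lemma}
\begin{proof}
Shift labels so that $y=y'$. If $j=0$, then (R2) shows that a function of $\ell$ has energy at most $1$. Otherwise let $M_1,\dots,M_j$ be the monogons of the list, which are common to $X$ and $X'$. Outside them, the trees have labels at least $y-3R/2$. So in each surface, the rest of $\{\ell<y-3R\}$ consists of $j$ strips between consecutive monogons. By (R2), the strips have width at most $\epsilon=e^{-R/3}$.

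Take an almost optimal $v'\colon X'\to[0,1]$ and average it over unit balls in the universal cover. This operator commutes with the Laplacian and contracts $L^2$, so the energy does not increase. The result is $L$-Lipschitz for a universal $L$. It equals $1$ on $H'_{y-4R+1}$ and $0$ off $H'_{y-5R-1}$.

Let $A$ be the complement of the strips in $X$. Define $f$ on $A$ to be $v'$ on the monogons and $1$ elsewhere. It is $L$-Lipschitz along paths in $A$. Comparing with $X'$, its values at two points on the boundary of one strip differ by at most $L$ times their label difference plus $L\epsilon$. Split a shortest path at its first and last visits to successive strips. This gives
\[
|f(a)-f(b)|\le Ld(a,b)+Lj\epsilon\qquad(a,b\in A).
\]
The function $v=\inf_{b\in A}(f(b)+2Ld(\cdot,b))$ is $2L$-Lipschitz on $X$ and within $Lj\epsilon$ of $f$ on $A$. It equals $f$ at distance more than $j\epsilon$ from the strips. The part of that neighborhood of the strips above level $y-7R$ has area $O(j^2\epsilon R)$. Truncate $v$ at $CLj\epsilon$ and $1-CLj\epsilon$ and rescale it to $[0,1]$. The result is admissible and has the required energy.
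\end{proof}

\begin{lemma}\label{lem:iid}
There is a law $\varrho_R$ on pairs (overshoot, deep tree) with the following property. Start the branching random walk from $k$ particles with labels at least $y+R/2$. Then the list at level $y$ is within total variation distance $o(kR^{-2})$ of a list of random length whose entries, given the length, are independent with law $\varrho_R$. This is uniform in the initial configuration.
\end{lemma}
\begin{proof}
Let $\nu_x$ be the law of the overshoot of the many-to-one walk started at height $x$ above a level. Its ladder heights have a density and a finite mean. So $\nu_x$ converges in total variation to a law $\nu$ as $x\to\infty$ \cite[Chapter~VII]{As}. Let $\varrho_R$ be the product of $\nu$ and $\Pi[\,\cdot\mid\text{deep}]$, and put $p=u(R)$.

A particle at a fixed height $y+x$ has on average one descendant in $\CL_y$, and each such descendant is deep independently with probability $p$. Compare its list with the list which has one $\varrho_R$-entry with probability $p$ and is otherwise empty. The total variation distance is at most $Cp$ for all $x$. By dominated convergence it is at most $p(\|\nu_x-\nu\|+o(1))$ as $R\to\infty$.

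Apply this to each particle of $\CL_{y+b}$, with $b$ fixed. Their overshoots have mean measure $k(\nu+o(1))$. So the total error is at most
\[
Ckp\Big(\int\|\nu_{b-t}-\nu\|\,\nu(dt)+o(1)\Big),
\]
and the integral tends to $0$ as $b\to\infty$.
\end{proof}

For a parameter $\eta>0$, define
\begin{equation}\label{eq:beta}
\beta(R)=\min\big\{\beta\ge1:\ \p[C_X(-5R,-6R)>\beta]\le\eta R^{-2}\big\}.
\end{equation}
This function is locally bounded, since $C_X(-5R,-6R)\le|X|/R^2$.

\begin{lemma}\label{lem:one}
Given $M$ and $\epsilon>0$, the following holds if $\eta$ is small and $R$ is large. Suppose that $\#\CL_{y+R}\le MR^2$, that its overshoots are at most $R/2$, and that the tree cut at $\CL_{y+R}$ has at most $e^{\sqrt R}/2$ edges. Then
\[
\p\big[C_X(y-2R,y-7R)>3\beta(R)\,\big|\,\CF_{y+R}\big]\le\epsilon.
\]
\end{lemma}
\begin{proof}
We first show that for each $j$, the list of $(X,-R)$ has length $j$ with probability at least $c_jR^{-2}$. Let $m=\#\CL_{-R}$. Overshoots have uniform exponential tails, so the list is nonempty with probability at least $u(3R)-o(R^{-2})$. The event $m>AR^2$ contributes at most $2/(AR^2)$ to this probability, and the event $m<R^2/A$ contributes at most $2u(R)^2R^2/A$. Hence for large $A$, we have $m/R^2\in[1/A,A]$ with probability at least $cR^{-2}$. Given $m$, the length is binomial with parameters $m$ and $u(R)$. This proves the claim.

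Call a list \emph{good} if it is the list of some tame $(X',-R)$ with $C_{X'}(-5R,-6R)\le\beta(R)$. Tameness fails with probability $o(R^{-2})$. By \eqref{eq:beta} and Lemma~\ref{lem:iid}, a list with law $\varrho_R^{\otimes j}$ is good except with probability $\eta/c_j+o(1)$.

Now condition on $\CF_{y+R}$. The list at $y$ has mean length at most $CM$, so we can choose $J$ so that its length exceeds $J$ with probability at most $\epsilon/3$. Tameness fails with probability $o(1)$. Take $\eta\le\frac\epsilon3\min_{j\le J}c_j$ and apply Lemmas~\ref{lem:iid} and~\ref{lem:compare}.
\end{proof}

\subsection{Annuli around every point}

Put $R_j=9^{-j}N^{1/4}$. We say that $j$ is \emph{good} for a cusp $x$ if $U(x,7R_j)$ exists and
\[
\capa\big(U(x,7R_j),U(x,R_j/2)\big)\le3\beta(R_j).
\]
Let $K'=\lfloor1.01K\rfloor$ and $I_K=\{K,\dots,K'\}$.

\begin{proposition}\label{prop:good}
If $\eta$ is small enough, the following holds w.h.p. For all $K\ge K_0$ with $R_{K'}\ge N^{0.015}$, every point of $X^\circ$ is within $R_{K'}/50$ of a cusp for which at least nine tenths of the elements of $I_K$ are good.
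\end{proposition}
\begin{proof}
Work under $\p$. Fix $y_*\le-11R_K$. Put $y_j=y_*+9R_j$, $\zeta_j=\#\CL_{y_j}/R_j^2$ and $\theta=c_*/300$. Let $G_j\in\CF_{y_j}$ be the event that the explored tree has at most $4N$ edges and that the overshoots at $y_i$ are at most $R_i/2$ for $K\le i\le j$.

On $G_{j+1}$, the particles of $\CL_{y_{j+1}}$ are at least $17.5R_{j+1}$ above $y_*-R_j$. Those of $\CL_{y_j}$ are at most $10R_j$ above it. Lemma~\ref{lem:brw}(i) therefore gives
\[
\E\big[e^{-\theta\zeta_{j+1}}\one_{G_{j+1}}\,\big|\,\CF_{y_j}\big]\le\p[\ell_*>y_*-R_j\mid\CF_{y_j}]\le e^{-2\theta\zeta_j}.
\]
So $\exp(\theta\sum_{K\le i<j}\zeta_i-\theta\zeta_j)\one_{G_j}$ is a supermartingale. Also $\p[\ell_*>y_*\mid\CF_{y_j}]\le e^{-\theta\zeta_j}$. With $G=G_{K'+1}\cap\{\ell_*>y_*\}$, it follows that
\[
\E\Big[\exp\Big(\theta\sum_{j\in I_K}\zeta_j\Big)\one_G\,\Big|\,\CF_{y_K}\Big]\le1.
\]
Let $L=\#I_K\ge K/100$. The conditional probability that $G$ holds and that $\zeta_j>M$ for at least $L/20$ indices is at most $e^{-\theta ML/20}$.

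Next apply Lemma~\ref{lem:one} successively, with $R=R_j$ and $y=y_*+8R_j$, so that $y-7R=y_{j+1}$. The conditional probability that $G$ holds, and that at least $L/20$ indices have $\zeta_j\le M$ and $C_X(y_*+6R_j,y_*+R_j)>3\beta(R_j)$, is at most $2^L\epsilon^{L/20}$. Choose $M$, then $\epsilon$, then $\eta$, so that both bounds are at most $9^{-13K}$.

Suppose that $o\in U(x_0,11R_K)$. Let $y_*$ be the point of the grid $\frac1{10}R_{K'}\Z$ just below the label of the horocycle of length $1$ at $x_0$. Then $G$ holds, $\CL_{y_K}$ is nonempty, and the bound $C_X(y_*+6R_j,y_*+R_j)\le3\beta(R_j)$ makes $j$ good. Moreover
\[
N^{1/2}\sum_{y_*}\p[\CL_{y_K}\ne\emptyset]\le CN^{1/2}/(R_KR_{K'})\le C9^{3K}.
\]
By \eqref{eq:reroot}, the expected fraction of cusps $x$ such that $U(x,11R_K)$ exists and more than a tenth of $I_K$ is bad is at most $C9^{-10K}$. W.h.p., for all $K\ge K_0$, this fraction is below $9^{-5K}$ and $U(x,11R_K)$ exists for every $x$. By Proposition~\ref{prop:volume}(i), every ball of radius $R_{K'}/50$ centered in the core reaches a larger fraction of the cusps.
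\end{proof}

From now on $\eta$ is fixed so that Proposition~\ref{prop:good} holds.

\subsection{The limiting energy}\label{subsec:limit}

Take a sequence $N\to\infty$ and numbers $\beta_N\to\beta_\infty\in[1,\infty]$ such that, for some $c>0$,
\begin{equation}\label{eq:betaN}
\beta_N\ge\beta(R)\quad\text{for all }1\le R\le cN^{1/4}.
\end{equation}
Assign each point of a surface to its nearest leaf. For a set $A$ of times, let $X[A]$ be the union of the cells of the leaves visited during $A$. Let $O_N(X)$ be the family of numbers $\capa(X[A],X[B])/\beta_N$, where $A\subseteq B$ are finite unions of closed rational intervals. It lies in a countable power of $[0,\infty]$, which is compact.

Pass to a subsequence along which $N^{1/2}\Pi[(\omega_N(\tau),O_N(X(\tau)))\in\cdot\,]$ converges, on each range $[\epsilon,2]$ of durations. This is possible because the law of $X(\tau)$ is bounded by a multiple of the Boltzmann measure on leaf-rooted trees. Let $\mathsf K(\omega,\cdot)$ be the conditional law of the second coordinate given the first in the limit.

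Pass to a further subsequence and a coupling of the laws $\Q_N$ in which the following converge a.s.: the objects of Section~\ref{subsec:tbm}, the least $K_0$ for Proposition~\ref{prop:good}, the family $O_N(X)$, and the family $O_N(X(\tau))$ for each $\epsilon$-branch $\tau$ and each rational $\epsilon$. Call the last two limits $O$ and $O_I$. Using $p_N$, we regard $\ol X$ as a conformal structure on $\s^2$. We write $\CE_N$ for its Dirichlet energy divided by $\beta_N$.

\begin{lemma}\label{lem:hyp}
Almost surely, the hypotheses (H1) and (H2) of Proposition~\ref{prop:hom} hold, with a deterministic constant. If $\ol U\subseteq S_I$, then the limiting capacity $c(K,U)$ is a fixed measurable function of $O_I$ and the subsets $\Gamma^{-1}(K)$, $\Gamma^{-1}(U)$ of $I$.
\end{lemma}
\begin{proof}
Let $c(K,U)$ be the infimum of $O(A,B)$ over pairs with $\Gamma^{-1}(K)\subseteq\operatorname{int}A$ and $B\subseteq\Gamma^{-1}(U)$. For such a pair, \eqref{eq:p} shows that $X[A]$ eventually contains a fixed neighborhood of $K$, and that $X[B]$ lies in a fixed compact subset of $U$. Conversely, given $K\subseteq\operatorname{int}K'$ and $\ol{U'}\subseteq U$, we can choose such a pair with $X[A]\subseteq K'$ and $U'\subseteq X[B]$ eventually. This proves (H1). If $\ol U\subseteq S_I$, then the cells involved lie well inside $M(\tau_N)$, and they are the same in $X$ and in $X(\tau_N)$. So the same formula holds with $O_I$.

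For (H2) we use a covering argument in the style of \cite{HK}. Let $g$ be $1$-Lipschitz and fix $\delta>0$. For each $z$ there are arbitrarily large $K$ such that more than a quarter of $I_K$ satisfies Lemma~\ref{lem:round}. Fix one which exceeds $K_0$ and for which all the radii $r$ are less than $\delta$. For large $N$, one of these indices $j$ is good for a cusp $x$ with $d_h(p_Nx,z)\le9^{-j}/40$. Then $U(x,7R_j)$ contains the complement of $B(z,Mr)$, and $U(x,R_j/2)$ avoids $B(z,3r)$. This gives a function $v$ with $\CE_N(v)\le4$ which takes values in $[0,1]$, equals $1$ on $B(z,3r)$ and vanishes off $B(z,Mr)$.

The radius may depend on $N$, but it takes finitely many values for each $z$. By compactness and Vitali's lemma, for all large $N$ there are finitely many disjoint disks $B(z_i,r_i)$ of this kind whose triples cover $\s^2$. Set
\[
g_N=\max_i\big(g(z_i)-3Mr_i+(3M+3)r_iv_i\big),
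\]
where the $i$th term is used only on $B(z_i,2Mr_i)$. That term is at least $g$ on $B(z_i,3r_i)$, and it is less than $g$ near $\partial B(z_i,2Mr_i)$. So $g_N$ is continuous, $|g_N-g|\le C\delta$, and $|dg_N|^2\le C\sum_ir_i^2|dv_i|^2$. The normalized energy of $g_N$ on a set is thus at most $C$ times the area of its $C\delta$-neighborhood. Letting $\delta\to0$ slowly proves (H2).
\end{proof}

Proposition~\ref{prop:hom} now gives a limiting energy $F(g)=\int\langle a\nabla g,\nabla g\rangle$ with $a$ bounded.

\begin{lemma}\label{lem:scalar}
Almost surely, $a(z)$ is a multiple of the identity for a.e.\ $z$.
\end{lemma}
\begin{proof}
\emph{Conditional independence.} Weight $\Q_N$ by the number of pairs $(\tau_1,\tau_2)$ of disjoint $\epsilon$-branches, and choose one such pair. Once both subtrees have at least $\epsilon N$ leaves, the sibling condition depends only on the rest of the tree. So given the rest, $(\tau_1,\tau_2)$ has law $\Pi\otimes\Pi$, conditioned on both sizes being at least $\epsilon N$ and on the total size lying in $[N,2N]$. The limiting size law has a density, so this conditioning passes to the limit. The snake of $T$ is obtained by inserting the two snakes into that of the rest. Hence, given $\omega$, the variables $O_I$ and $O_{I'}$ of two disjoint branches are independent, with laws $\mathsf K(\omega_I,\cdot)$ and $\mathsf K(\omega_{I'},\cdot)$. This remains true given $(h,\omega)$, since the embedding uses only $\omega$ and independent randomness.

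By Lemma~\ref{lem:hyp} and \eqref{eq:F}, the restriction of $a$ to $S_I$ is a function of $O_I$ and $\Gamma|_I$. By Lemma~\ref{lem:germ}, almost every pair of points lies in the slices of two disjoint branches. So for each test function $\psi$, the conditional variance of $\int\psi a$ given $(h,\omega)$ is zero. Thus $a$ is a function of $(h,\omega)$, and its restriction to $S_I$ is computed from $\Gamma|_I$ and $\mathsf K(\omega_I,\cdot)$-almost any value of $O_I$. Reflection of trees preserves $\Pi$, so this rule is unchanged by time reversal.

\emph{Rotation invariance.} Fix a typical $z$, and define $a(z)$ as a limit of averages. By Lemma~\ref{lem:germ}, in any coupling of two copies,
\begin{equation}\label{eq:rot}
a'(z)=\theta^{-1}a(z)\theta\quad\text{a.s.\ on the event that }h'=h\circ\theta\text{ near }z.
\end{equation}
First take $\theta$ to be the identity and the copies to be conditionally independent given $h|_{B(z,r)}$. This shows that $a(z)$ is determined by $h|_{B(z,r)}$ for every $r$. The germ $\sigma$-algebra of a GFF at a point is trivial, so $a(z)$ is deterministic.

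By the same triviality and backward martingale convergence, the law of $h|_{B(z,r)}$ approaches that of a rotationally invariant GFF in total variation as $r\to0$. So for every $\theta$ there is a coupling in which the event in \eqref{eq:rot} has positive probability. The symmetric matrix $a(z)$ therefore commutes with all rotations.
\end{proof}

\subsection{Removing the normalization}

Under $\Q_N$, let $\varphi_N$ be the uniformizing map normalized at the leaves visited at the three uniform times. We orient $\ol X$ by $p_N$.

\begin{proposition}\label{prop:conf}
The function $\beta$ is bounded on $[1,\infty)$. Under $\Q_N$, we have $\varphi_N\circ p_N^{-1}\to\mathrm{id}$ uniformly, in probability.
\end{proposition}
\begin{proof}
Suppose that $\beta$ is unbounded. Choose $R\to\infty$ with $2\beta(R)\ge\sup_{[1,R]}\beta$. Fix $t>0$, and put $N=\lfloor tR^4\rfloor$ and $\beta_N=2\beta(R)$. Then \eqref{eq:betaN} holds with $\beta_\infty=\infty$. By Lemma~\ref{lem:scalar} and Proposition~\ref{prop:hom}(iii), every subsequential limit $F$ vanishes on smooth functions. So, in probability, the capacities between sets at a fixed positive spherical distance are uniformly $o(\beta_N)$.

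The sets $H_{-5R}$ and $\ol X\setminus H_{-6R}$ are connected and at hyperbolic distance at least $R$. If both come within $R/4$ of the core, then their images under $p_N$ stay at positive distance. Otherwise the $R/4$-neighborhood of one of them lies in a cusp neighborhood, and a Lipschitz cutoff has energy at most $1$. By \eqref{eq:reroot},
\[
\p\big[C_X(-5R,-6R)>\beta(R)/2,\ N\le n\le2N\big]=o(R^{-2}).
\]
Finitely many values of $t$ cover the range $\delta R^4\le n\le R^4/\delta$. Larger $n$ have probability at most $C\delta^{1/2}R^{-2}$. For smaller $n$, either $\ell_*>-4R$ and the capacity is at most $1$ by (R2), or Lemma~\ref{lem:brw}(iii) bounds the probability by $CR^{-2}\exp(-c\delta^{-1/4})$. Hence $\p[C_X(-5R,-6R)>\beta(R)/2]=o(R^{-2})$. This contradicts \eqref{eq:beta}.

We may therefore take $\beta_N=\sup\beta$ along any subsequence. Then $a\le1/\beta_N$ by Proposition~\ref{prop:hom}(iii). So the maps $P_N\circ\varphi_N^{-1}\colon\s^2\to\s^2$, with $P_N$ as in Proposition~\ref{prop:hom}(ii), have energy at most $8\pi+o(1)$. They are within $o(1)$ of the homeomorphisms $p_N\circ\varphi_N^{-1}$, which asymptotically fix $0,1,\infty$. By the Courant--Lebesgue lemma, these homeomorphisms are equicontinuous. Any limit has degree one and energy at most $8\pi$, so it is holomorphic. It is thus a M\"obius transformation with three fixed points, hence the identity.
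\end{proof}

\section{The spectrum converges}\label{sec:spec}

\subsection{There are no traps}

Let $\mu_N$ be the image of the normalized area under $\varphi_N$, and let $\mu_N^\circ$ be the part which comes from the core. Define
\[
\kappa_N(\delta)=\sup_{z\in\s^2}\int\log_+\frac{\delta}{|z-w|}\,\mu_N^\circ(dw)=\sup_{z\in\s^2}\int_0^\delta\mu_N^\circ(B(z,r))\frac{dr}r.
\]

\begin{proposition}\label{prop:traps}
Under $\Q_N$, $\kappa_N(\delta)\to0$ in probability as $N\to\infty$ and then $\delta\to0$.
\end{proposition}
\begin{proof}
\emph{Short geodesics.} We use Mirzakhani's integration formula \cite{Mi}, the estimate \eqref{eq:vol}, and the fact that opening a cusp to a boundary of length at most $1$ changes the volume by a bounded factor. They show that for $l\le1$, the expected number of simple closed geodesics of length at most $l$ with at least $m$ cusps on each side is at most
\begin{equation}\label{eq:short}
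Cl^2\sum_{m\le k\le(n+1)/2}n^{7/2}k^{-5/2}(n+1-k)^{-5/2}\le Cl^2Nm^{-3/2}.
\end{equation}
In particular, w.h.p.\ the systole is at least $N^{-0.51}$. A Jordan domain with $k$ cusps and perimeter at most $1$ has area at most $2\pi k+1$, by Gauss--Bonnet and the isoperimetric inequality. Put $l(s)=\min(1/2,s^{0.8}N^{1/4})$. With $l=l(s)$ and $m=csN$, the bound \eqref{eq:short} is at most $Cs^{0.1}$. So w.h.p., for all dyadic $s\in[N^{-0.9},s_0]$, every Jordan curve with area at least $s|X|$ on both sides has length at least $l(s)$.

\emph{Doubling the enclosed area.} By Proposition~\ref{prop:conf}, $\mu_N$ converges to a measure without atoms. So we may choose $r_0$ such that, with probability close to $1$, every disk of radius $r_0$ has mass at most $s_0$. Fix $z$ and a dyadic $s\in[N^{-0.9},s_0]$. Suppose that $r<r'\le r_0$ and that both $B(z,r)$ and $B(z,r')$ have mass in $[s,2s]$. We claim that
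\begin{equation}\label{eq:mod}
\log(r'/r)\le Cs^{-0.95}.
\end{equation}
By the length--area inequality, it suffices to find $\rho\ge0$ on $X$ with $\int\rho^2\le Cs^{-0.95}$ whose integral along the preimage of each intermediate circle is at least $1$.

The inner disk has hyperbolic area more than $1$, so it meets the core. The collars between the horocycles of lengths $1$ and $2$ are disjoint and have area $1$. Put $L=2s^{0.249}N^{1/4}$. Since $0.249\cdot4.01<1$, Proposition~\ref{prop:volume}(i) shows that a ball of radius $L$ about a point of the core contains core area more than $2s|X|$. So there is a shortest geodesic $\gamma$ of length at most $L$, with both ends in the core, which crosses every intermediate circle. It stays within bounded distance of the core.

Suppose first that $s\le N^{-0.21}$. Let $\rho$ equal $1/l(s)$ on the $l(s)$-neighborhood of $\gamma$ and $0$ elsewhere. It is admissible, and
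\[
\int\rho^2\le CL/l(s)\le C\max\big(s^{0.249-0.25/0.21},\,s^{0.249-0.8}\big)\le Cs^{-0.95}.
\]
Suppose next that $s>N^{-0.21}$. Choose $K$ with $9^{-K}\asymp s^{1.06}$. Then $7R_K\le s^{1.05}N^{1/4}$ and $R_{K'}\ge s^{1.08}N^{1/4}\ge N^{0.015}$. Apply Proposition~\ref{prop:good} at points spaced $R_{K'}/50$ apart along $\gamma$. Since $\beta$ is bounded, we get at most $Cs^{0.249-1.08}$ functions $v_i$ of bounded energy. Each point of $\gamma$ is a zero of some $v_i$, and $v_i=1$ on $U(x_i,7R_K)$ for a cusp $x_i$. Both sides of an intermediate circle have area at least $s|X|$. By Proposition~\ref{prop:volume}(ii), the circle therefore meets the connected set $U(x_i,7R_K)$. So $\rho=\max_i|\nabla v_i|$ is admissible, and $\int\rho^2\le Cs^{-0.831}$. This proves \eqref{eq:mod}.

Summing \eqref{eq:mod} over dyadic $s$ gives, for all $z$ and all $t>0$,
\begin{equation}\label{eq:mass}
\mu_N(B(z,r_0e^{-t}))\le Ct^{-1/0.95}+CN^{-0.9}.
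\end{equation}

\emph{The smallest scales.} The injectivity radius on the core is at least $cN^{-0.51}$. On $X$, the map $\varphi_N$ is univalent and omits $0$ and $\infty$. By Koebe's theorems, the logarithm of its spherical derivative is $CN^{0.51}$-Lipschitz on the core. W.h.p.\ the core has diameter at most $N^{0.26}$ and its image has diameter at least $1$. So the spherical derivative is at least $\exp(-N^{0.78})$ on the core, and
\[
\mu_N^\circ(B(z,r))\le Cr^2\exp(2N^{0.78}).
\]
Use this for $t\ge N^{0.8}$, and use \eqref{eq:mass} for smaller $t$. We obtain
\[
\kappa_N(r_0e^{-t})\le Ct^{-0.05}+CN^{-0.1}.\qedhere
\]
\end{proof}

\subsection{Fixing the number of cusps}

\begin{proposition}\label{prop:fixed}
The convergence statements of Propositions~\ref{prop:conf} and~\ref{prop:traps} hold for $X_n$, with $N=n$.
\end{proposition}
\begin{proof}
We first claim that for any set $E$ of trees, the expected number of $\epsilon$-branches of $X_n$ which belong to $E$ is at most $C_\epsilon n^{1/2}\Pi[E]$. View the rest of the tree from the cut point, as a $\Pi$-tree with a marked leaf. Given everything else, the large sibling must have one prescribed size, which is at least $\epsilon n$. This has probability at most $C_\epsilon n^{-3/2}$. The number of choices for the marked leaf, on the event that it is at most $n$, has mean at most $Cn^{1/2}$. Dividing by the total weight $cn^{-3/2}$ of trees of size $n$ proves the claim.

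So if $\tau_n$ converges to a branch $I$, then Propositions~\ref{prop:conf} and~\ref{prop:traps} apply to $X(\tau_n)$. Let $\psi_n$ be the restriction of its uniformizing map to $M(\tau_n)$. By Theorem~\ref{thm:ms}, $\psi_n\circ p_n^{-1}$ converges locally uniformly on $S_I$ to a map $\psi_I$ which is determined by $\omega$, up to normalization. It takes the embedded path of $\omega$ to the embedded path of $\omega_I$.

Under $\Q_N$, the map $\psi_I$ is the limit of the injective maps $\psi_N\circ\varphi_N^{-1}$, which are conformal or anticonformal. It is nowhere locally constant, so it is locally conformal or anticonformal. This is an almost sure property of $\omega$ which is invariant under scaling. It therefore also holds for a snake of duration $1$.

The branch points of the tree of $e$ accumulate at its root. So there are branches increasing to $(0,1)$, and the slices cover the complement of the geodesic from $\Gamma(0)$ to $x_*$. Now repeat the construction with a sequence of independent choices of the origin and the root leaf in the same surface. Along a subsequence, the limiting snakes all code the same metric measure space. By Theorem~\ref{thm:ms} they give it the same conformal structure. Almost surely two of the exceptional geodesics are disjoint, so finitely many slices cover $\s^2$.

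Each of the univalent maps $\varphi_n\circ\psi_n^{-1}$ locally omits two of the points $0,1,\infty$, so these maps form a normal family. Hence $\varphi_n\circ p_n^{-1}$ has uniform subsequential limits. They are holomorphic, have degree one and fix $0,1,\infty$, so they equal the identity. It follows that the derivatives of $\varphi_n\circ\psi_n^{-1}$ are locally bounded above and below. The bound on $\kappa$ therefore transfers from the finitely many surfaces $X(\tau_n)$ to $X_n$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
Conjugate $h$ and $p_n$ simultaneously with probability $1/2$. The orientation which $p_n$ gives to $X_n$ is then uniform, so the oriented surface has the Weil--Petersson law. Part (i) and the weak convergence $\mu_n\to\mu_h$ follow from \eqref{eq:p} and Proposition~\ref{prop:fixed}.

For (ii), let $u_\delta(z)$ be the average of $u$ over $B(z,\delta)$. Then
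\[
|u-u_\delta|(z)\le C\int_{B(z,\delta)}\frac{|\nabla u(w)|}{|z-w|}\,dw.
\]
View the right side as an operator from $L^2(dw)$ to $L^2(\mu_n^\circ)$, applied to $|\nabla u|$. Its product with its adjoint has kernel at most $C\log_+(4\delta/|z-z'|)$. Schur's test gives
\[
\int(u-u_\delta)^2d\mu_n^\circ\le C\kappa_n(4\delta)D(u).
\]
Hardy's inequality bounds the integral of $v^2$ over a cusp neighborhood by a constant times the sum of its integral over the adjacent collar and the energy of $v$ on the two sets. Summing over cusps gives $\int v^2d\mu_n\le C\int v^2d\mu_n^\circ+CD(v)/n$. Hence
\begin{equation}\label{eq:compact}
\int(u-u_\delta)^2d\mu_n\le C\big(\kappa_n(4\delta)+n^{-1}\big)D(u).
\end{equation}
For fixed $\delta$, the map $u\mapsto u_\delta$ is compact from $H^1(\s^2)$ to $C(\s^2)$. So $\int u_\delta^2\,d\mu_n\to\int u_\delta^2\,d\mu_h$ uniformly on the unit ball. The bound \eqref{eq:compact} passes to $\mu_h$, and letting $\delta\to0$ proves (ii). It also shows that $\int u^2d\mu_h$ extends to a compact quadratic form on $H^1(\s^2)$.

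For (iii), let $\mathcal B$ be Brownian motion on $\s^2$. Let $A_n$ and $A$ be its additive functionals with Revuz measures $\mu_n$ and $\mu_h$. The two processes in (iii) are $\mathcal B\circ A_n^{-1}$ started from $\mu_n$ and $\mathcal B\circ A^{-1}$ started from $\mu_h$. Polarizing (ii) against the constant function shows that $\mu_n\to\mu_h$ in $H^{-1}$. For stationary $\mathcal B$, the forward--backward martingale bound \cite[Chapter~5]{FOT} gives
\[
\E\sup_{t\le t_0}|A_n(t)-A(t)|^2\le C_{t_0}\|\mu_n-\mu_h\|_{H^{-1}}^2.
\]
Fix $\delta>0$. The law of $\mathcal B_\delta$ started from $\mu_n$ has a bounded density and converges in total variation. So $\mathcal B$ converges jointly with the increments of $A_n$ after time $\delta$. For the initial piece,
\[
\E_{\mu_n}A_n(\delta)\le e\,\big\langle\mu_n,(\delta^{-1}-\tfrac12\Delta)^{-1}\mu_n\big\rangle,
\]
which tends to $0$ as $n\to\infty$ and then $\delta\to0$. Thus $(\mathcal B,A_n)$ converges in law to $(\mathcal B,A)$. The functional $A$ is continuous, strictly increasing and unbounded \cite{GRV}, so the time changes converge.
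\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Let $q_n(u)=\int u^2d\mu_n$ and $q(u)=\int u^2d\mu_h$. Points have zero capacity and $q_n$ is bounded on $H^1(\s^2)$. So $\varphi_n$ identifies the form domain of the hyperbolic Laplacian with $H^1(\s^2)$, and
\[
\frac1{1+|X_n|\lambda_k(X_n)}=\sup_{\dim V=k+1}\ \inf_{u\in V\setminus\{0\}}\frac{q_n(u)}{D(u)+q_n(u)}.
\]
Since $q(1)=1$, the form $D+q$ is equivalent to the squared $H^1$ norm. By Theorem~\ref{thm:bm}(ii), the quotients converge uniformly to $q/(D+q)$. So $|X_n|\lambda_k(X_n)\to\Lambda_k$ in probability. The $\Lambda_k$ are finite because $\mu_h$ has infinite support. Finally, $q$ is compact and $D$ vanishes only on constants, so $\Lambda_1>0$.
\end{proof}

\appendix

\section{Limits of conformal structures}\label{app}

Our first lemma is of a type which goes back to Whyburn. We apply it to $\ol X$, with the cusp neighborhoods replaced by round hemispheres.

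\begin{lemma}\label{lem:homeo}
Let $Y_N$ and $Y$ be length spaces homeomorphic to $\s^2$, and let $f_N\colon Y_N\to Y$ be $o(1)$-isometries. Then there are homeomorphisms within $o(1)$ of $f_N$.
\end{lemma}
\begin{proof}
Paths in $Y$ lift to paths in $Y_N$ up to an error $o(1)$. Draw a $3$-connected cubic graph $G$ in $Y$ with small faces, and lift its edges. Two lifts can meet only near a common vertex. Erasing loops and keeping a tripod near each vertex gives an embedded copy $G_N$ of $G$. By Whitney's theorem, $G_N$ and $G$ have the same facial cycles.

Fix a face of $G$ and a slightly larger closed Jordan domain around it. A point which $f_N$ maps outside this domain can be joined to a distant vertex of $G_N$ by a lifted path which avoids the corresponding facial cycle. So the point is not in the corresponding face of $G_N$. Extend the map $G_N\to G$ over the faces by the Schoenflies theorem, and let the mesh of $G$ tend to $0$ slowly.
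\end{proof}

Now consider a sequence of conformal structures on $\s^2$, each pulled back from a Riemann sphere by a homeomorphism. Let $\beta_N\to\beta_\infty\in[1,\infty]$. Let $\CE_N$ and $c_N$ be the energies and capacities divided by $\beta_N$. We assume the following.
\begin{enumerate}
\item[(H1)] For $K$ compact and $U\supseteq K$ open, the numbers $\inf\limsup_Nc_N(K',U')$ and $\inf\liminf_Nc_N(K',U')$ have a common value $c(K,U)$. The infima are over $K\subseteq\operatorname{int}K'$ and $\ol{U'}\subseteq U$.
\item[(H2)] Each coordinate function of $\s^2\subseteq\R^3$ is a uniform limit of functions $g_N$ whose measures $\beta_N^{-1}|dg_N|^2$ have bounded mass and have all limit points at most $C$ times area.
\end{enumerate}
Parts (i) and (ii) below combine Maz'ya's truncation argument \cite{Ma} with standard localization arguments for $\Gamma$-convergence \cite{DM}. Part (iii) is the duality statement.

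\begin{proposition}\label{prop:hom}
\begin{enumerate}
\item[(i)] For continuous $g\ge0$, put
\begin{equation}\label{eq:F}
F(g)=\sup_{\delta>0}\ \delta^2\sum_{k\ge0}c\big(\{g\ge(k+1)\delta\},\{g>k\delta\}\big).
\end{equation}
Then $\liminf\CE_N(g_N)\ge F(g)$ whenever $g_N\to g$ uniformly, and $\CE_N(g_N)\to F(g)$ for some such sequence, which we call optimal. We extend $F$ to all continuous $g$ by adding constants.
\item[(ii)] There is a bounded field $a$ of nonnegative symmetric matrices such that $F(g)=\int\langle a\nabla g,\nabla g\rangle$ for smooth $g$. There are maps $P_N\to\mathrm{id}$, smooth in the $N$th structure, such that $g\circ P_N$ is optimal and its normalized energy measure converges to $\langle a\nabla g,\nabla g\rangle\,dz$.
\item[(iii)] If $a=\alpha\,\mathrm{Id}$, then $\alpha\in\{0,1/\beta_\infty\}$ almost everywhere.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Suppose that $g_N\to g$. Truncating $g_N$ to the disjoint ranges $[k\delta+\epsilon,(k+1)\delta-\epsilon]$ gives test functions for the capacities in \eqref{eq:F}. Letting $\epsilon\to0$ gives the lower bound. Conversely, take $\delta$ times the sum of almost optimal potentials for these capacities. This function is within $\delta$ of $g$, and the gradients of the summands are carried by disjoint sets. A diagonal argument gives an optimal sequence.

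(ii) Let $x_N=(x_N^1,x_N^2,x_N^3)$ be smooth optimal sequences for the coordinates, and put $P_N=x_N/|x_N|$. Suppose that $w_N\to0$ uniformly with $\CE_N(w_N)$ bounded. Comparing $x_N^i$ with $x_N^i+tw_N$ shows that $\CE_N(x_N^i,w_N)\to0$. Applying this to $\psi(x_N)w_N$ gives
\[
\beta_N^{-1}\int\psi(x_N)\langle dx_N^i,dw_N\rangle\to0\quad\text{for all smooth }\psi.
\]
By the chain rule, the same holds with $g\circ P_N$ in place of $x_N^i$. So the energy measure of $g\circ P_N$ is asymptotically no larger than that of any other sequence converging to $g$ with bounded energy. In particular $g\circ P_N$ is optimal. By (H2), every limit point of the measures $\beta_N^{-1}\langle dP_N^i,dP_N^j\rangle$ has a bounded density, which defines $a$. Since $F$ determines $a$, the limit point is unique.

(iii) \emph{Blowing up.} Work in a conformal chart, and now write $P_N=(x_N,y_N)$. In the disks of radius $r$ centered on $3r\Z^2$, within a bounded part of the chart, replace $x_N$ and $y_N$ by the functions $\wt x_N$ and $\wt y_N$ which have the same boundary values and are harmonic in the $N$th structure. This changes them by at most $2r+o(1)$. It lowers their energies by the energies of the differences. By optimality, the latter tend to $0$ as $N\to\infty$ and then $r\to0$.

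Suppose that the conclusion fails on a set of positive area. By the Lebesgue density theorem, we can choose a sequence of these disks, with $r\to0$ and $N\to\infty$ quickly, such that after rescaling to the unit disk:
\begin{itemize}
\item $\delta_N:=\sup|P_N-\mathrm{id}|\to0$ and $\CE_N(x_N-\wt x_N)+\CE_N(y_N-\wt y_N)\to0$;
\item the measures $\beta_N^{-1}\langle dP_N^i,dP_N^j\rangle$ converge to $\alpha\,\mathrm{Id}$, for a constant $\alpha\notin\{0,1/\beta_\infty\}$.
\end{itemize}
Let $V_N$ be the harmonic conjugate of $\wt x_N/\beta_N$ with $V_N(0)=0$. Then $du\wedge dV_N=\beta_N^{-1}\langle du,d\wt x_N\rangle$ for every $u$. Hence
\begin{equation}\label{eq:flux}
dx_N\wedge dV_N\to\alpha\,dz,\qquad dy_N\wedge dV_N\to0.
\end{equation}
By the Cauchy--Schwarz inequality, all limit points of $|dP_N\wedge dV_N|$ are at most $C\,dz$.

\emph{The conjugates converge.} By the maximum principle, almost every value which $V_N$ takes on $B(z,\rho)$ has a level curve crossing $B(z,2\rho)\setminus B(z,\rho)$. The coarea formula gives
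\[
(\rho-2\delta_N)\operatorname{osc}_{B(z,\rho)}V_N\le\int_{B(z,2\rho)}|dP_N\wedge dV_N|\le C\rho^2+o(1).
\]
So along a subsequence, $V_N$ converges locally uniformly to a Lipschitz function $V$.

\emph{Identifying the limit.} We claim that for each test function $\psi$,
\begin{equation}\label{eq:jac}
\int V_N\,\psi(P_N)\,dx_N\wedge dy_N\to\int V\psi\,dz.
\end{equation}
This needs an argument, because $|dx_N\wedge dy_N|$ may have mass of order $\beta_N$. For a regular value $t$, let $m_t(z)$ be the signed number of preimages of $z$ under $P_N$ in $\{V_N>t\}$. Then $2\pi(m_t(z)-\one_{\{V_N(z)>t\}})$ is the change of $\arg(P_N-z)$ along $\{V_N=t\}$, minus the change of $\arg(\cdot-z)$.

Outside $B(z,2\delta_N)$, the two arguments stay within $\pi/2$ of each other modulo $2\pi$. So only those arcs of $\{V_N=t\}\cap B(z,10\delta_N)$ which meet $B(z,2\delta_N)$ contribute. Each of them is a simple crosscut of that disk, so it winds by at most $2\pi$ about $z$. On each, the integral $\int|dP_N|/|P_N-z|$ bounds the winding of the image, and it is at least $\log3$. Therefore
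\[
\big|m_t(z)-\one_{\{V_N(z)>t\}}\big|\le C\int_{\{V_N=t,\ |P_N-z|\le11\delta_N\}}\frac{|dP_N|}{|P_N-z|}.
\]
The integral of the right side over $t$ and over $z\in\operatorname{supp}\psi$ is at most $C\delta_N\int|dP_N\wedge dV_N|$, which tends to $0$. Writing $V_N$ as an integral of indicators of its level sets proves \eqref{eq:jac}.

Integrating by parts in \eqref{eq:flux} against $\psi(P_N)$ and using \eqref{eq:jac}, we find that $\partial_yV=\alpha$ and $\partial_xV=0$. So $V=\alpha y$.

\emph{Conclusion.} The functions $w_N=\psi(P_N)(y_N-V_N/\alpha)$ have compact support and bounded $\CE_N$, and they tend to $0$ uniformly. Since $\wt y_N$ is harmonic, $\CE_N(y_N,w_N)\to0$. Expanding this gives
\[
\alpha\int\psi=\lim\frac1{\alpha\beta_N}\int\psi(P_N)\langle dy_N,dV_N\rangle=\lim\frac1{\alpha\beta_N^2}\int\psi(P_N)\,d\wt x_N\wedge dy_N.
\]
The map $P_N$ has degree one, so the last integral is $\int\psi+o(\beta_N)$. Hence $\alpha=1/\beta_\infty$, a contradiction.
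\end{proof}

\end{document}
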